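\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\Hom{\operatorname{Hom}}\def\Ext{\operatorname{Ext}}\def\Ind{\operatorname{Ind}}
\def\HH{\operatorname{Hom}^\bullet}
\def\GS{\mathfrak S}\def\CA{\mathcal A}\def\CD{\mathcal D}\def\CK{\mathcal K}
\def\CU{\mathcal U}\def\CP{\mathcal P}\def\DD{\mathbb D}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\la{\lambda}
\def\sh#1{\langle #1\rangle}

\begin{document}

\title{Chamber algebras and blocks of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an arrangement of hyperplanes in $\R^w$ to each symmetric group block of weight $w<p$. We prove that the corresponding block of the Schur algebra is Koszul dual, in the derived sense, to an explicit algebra of operators built on the chambers. When $p$ exceeds an explicit bound depending only on $w$, both algebras are standard Koszul, and the symmetric group block is Morita equivalent to a truncation of a symmetric standard Koszul algebra graded in degrees $0,\ldots,2w$. This proves the conjecture of Chuang and Turner in every weight, for all but finitely many primes.
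\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Blocks and hyperplanes}
How much of a symmetric group block of weight $w$ can be seen in $w$ dimensions?

Such a block $B_\kappa$ is specified by a $p$-core $\kappa$. When $w<p$ its derived category is that of a wreath product \cite{CK,CR}, and for Rouquier's special cores the Morita type is known as well \cite{CK,EK}. For general cores there are presentations of Khovanov--Lauda--Rouquier (KLR) type \cite{BK,MW}, but these involve at least $pw$ strands.

Chuang and Turner predicted that the general block is governed by an infinite dimensional algebra $\CA_\tau$, akin to their Cubist algebras. They conjectured that for $w<p$ the block $B_\kappa$ is Morita equivalent to $e\CA e$, where $\CA$ is symmetric, standard Koszul and graded in degrees $0,\ldots,2w$, and $e$ is an idempotent \cite[\S10]{CT}. We construct these algebras, and prove the conjecture for all primes
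\[ p>N(w):=(3w^2)^{w^2\cdot w!}. \]

Let $q_0,\ldots,q_{p-1}$ be the first empty positions on the runners of an abacus for $\kappa$, and put $\theta_s=q_s/p$. Cut $\R^w$ into chambers along the hyperplanes
\[ x_a=\theta_s,\qquad x_a=x_b+1,\qquad x_a=x_b. \]
Place a polynomial ring in $w$ variables in each chamber. Cross hyperplanes of the first two kinds by multiplication operators, cross those of the third kind by divided differences, and allow the coordinates to be permuted. After killing the chambers which extend to $-\infty$, we are left with a finite dimensional graded algebra $V_\theta$, the \emph{chamber algebra}. Let $S_\kappa$ be the block of the Schur algebra corresponding to $B_\kappa$. Our results are as follows.
\begin{itemize}
\item For every $p>w$ there is a Koszul duality between the derived categories of $V_\theta$ and $S_\kappa$. It takes standard modules to costandard modules, and determines the Morita types of $S_\kappa$ and $B_\kappa$ (Theorem~\ref{duality}, Remark~\ref{morita}).
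\item For $p>N(w)$ the algebra $S_\kappa$ is standard Koszul, and the Ext algebra of its simple modules is the basic algebra of $V_\theta$ (Theorem~\ref{Skoszul}).
\item For $p>N(w)$, extending $\theta$ to a doubly infinite sequence $\tau$ yields a symmetric standard Koszul algebra $\CA_\tau=V_\tau^!$, graded in degrees $0,\ldots,2w$, with $B_\kappa$ Morita equivalent to $e\CA_\tau e$ (Theorems~\ref{symmetric} and~\ref{conjecture}).
\end{itemize}
We do not prove the conjecture for $w<p\le N(w)$. Some restriction on $p$ is to be expected, in view of Williamson's counterexamples to James's conjecture \cite{Wi}.

For $q$-Schur algebras in characteristic zero, the analogue of our duality is a case of the level-rank duality conjectured by Chuang and Miyachi, and proved by means of affine Lie algebras \cite{SVV,RSVV}. Webster expressed it in terms of weighted KLR algebras \cite[Theorem C]{W3}, and $V_\theta$ is one of his algebras, attached to the Jordan quiver \cite{W2}. Blocks with different numbers of runners were compared in \cite{CM}. Reducing these results modulo $p$ gives information only when $p$ is large relative to the quantum characteristic, and for symmetric groups the two are equal. The modular Koszul duality of \cite{AMRW} would here concern a root system whose rank grows with the degree of the symmetric group, whereas $V_\theta$ has rank $w$.

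Our method is to construct the standard modules of $V_\theta$ from the vertices of the arrangement, and to see how they mutate when $\theta$ moves. We then match these mutations with the equivalences of Chuang and Rouquier, beginning at a Rouquier block. This last step follows the plan used in weight two in \cite[\S11]{CT}.

\subsection{The case $w=2$}
In the half-plane $x_1<x_2$ the arrangement is a rectangular grid, crossed by the single line $x_2=x_1+1$. The grid point $(\theta_s,\theta_t)$ lies below this line exactly when $q_t-q_s<p$, which is the condition defining the pyramid of the block. Away from the diagonal, the dual graph is a rhombus tiling with one staircase running through it. This is the picture found by Peach, and by Chuang and Turner \cite[\S11]{CT}.

In any weight, the part of $\CA_\tau$ far from the diagonals has relations of the same three kinds as Peach's rhombal algebras (Proposition~\ref{generic}). A Cubist description of this sort was predicted by Turner, and a numerical version was proved by Chuang, Miyachi and Tan \cite{CMT}. In this region $V_\tau$ looks like the hyperplane algebras of \cite{BLPW}. The divided differences account for the rest of the block.

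\section{Combinatorics of chambers}

\subsection{Chambers}
Fix $w\ge1$ and a nonempty finite set $I$. The group $\GS=\GS_w$ acts on the space $\R^I\times\R^w$, whose coordinates we write $(\theta_s,x_a)$. We call the $\theta_s$ \emph{marks}. The \emph{walls} are the functions $x_a-\theta_s$ and $x_a-x_b-1$ ($a\ne b$), or their zero sets. The \emph{mirrors} are the hyperplanes $x_a=x_b$. Walls and mirrors divide the space into \emph{chambers}. A gallery of adjacent chambers is \emph{minimal} if it crosses no hyperplane twice.

Let $d(C,C')$ be the number of walls separating $C$ from $C'$, minus twice the number of mirrors which do so. If $n$ of the separating walls involve marks, then
\begin{equation}\label{growth} d(C,C')\ge n-w(w-1). \end{equation}

We always take $\theta\in\R^I$ to be \emph{generic}, meaning that $\theta_s-\theta_t\notin\Z$ for $s\ne t$. A \emph{$\theta$-chamber} is a chamber meeting the slice $\{\theta\}\times\R^w$. It is \emph{left-unbounded} if $\sum x_a$ is unbounded below on its intersection with the slice. This does not depend on the slice, and it implies that some $x_a$ is smaller than all the marks. \emph{Right-unbounded} chambers are defined likewise.

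\subsection{Cones}
A point $u=(\theta,v)$ is \emph{integral} if each $v_a$ has the form $\theta_{s(a)}+c_a$ with $c_a\in\Z$. Every vertex of the arrangement in the slice is integral. In terms of the functions $\xi_a=x_a-\theta_{s(a)}-c_a$, the hyperplanes through $u$ are $\xi_a=0$ for $c_a=0$, and $\xi_a=\xi_b$ for $s(a)=s(b)$ and $|c_a-c_b|\le1$.

A chamber is \emph{at $u$} if its closure contains $u$. It is \emph{steady} at $u$ if all the $\xi_a$ are positive on it. On an unsteady chamber $\sum\xi_a$ takes negative values, since the negative $\xi_a$ can be decreased simultaneously without crossing a hyperplane through $u$.

Let $\Lambda$ be the set of $I$-tuples $\la=(\la^s)$ of partitions of total size $w$. Number the boxes of $\la$ from $1$ to $w$. Let $u_\la(\theta)$ be the integral point for which $s(a)$ is the component, and $c_a$ the content, of box $a$. Its $\GS$-orbit determines $\la$. Let $c_\theta(\la)$ be the value of $\sum x_a$ at this point, and write
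\[ \la<_\theta\mu\quad\text{if}\quad c_\theta(\la)<c_\theta(\mu). \]

Let $\Gamma_\la$ be the region where the $\xi_a$ are positive, and increase along the rows and down the columns of each $\la^s$. It is a region of the arrangement of hyperplanes through $u_\la(\theta)$, and it is independent of $\theta$. It contains exactly one chamber $C_\la=C_\la(\theta)$ at $u_\la(\theta)$, and no left-unbounded chamber. Replacing $\xi$ by $-\xi$ gives the opposite region $\bar\Gamma_\la$.

\section{Some algebraic preliminaries}

We work over a field $k$. A linear category with finitely many objects is regarded as an algebra, and its modules are covariant functors. Gradings are shifted by $M\sh n_j=M_{j-n}$. We write $\HH(X,Y)$ for the sum of the spaces $\Hom(X,Y\sh j[i])$, omitting $j$ in ungraded categories. The subcategory \emph{generated} by some objects is the smallest thick subcategory containing all their shifts.

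A family $(X_\la)$ indexed by a finite poset is \emph{exceptional} if $\HH(X_\mu,X_\la)$ is finite dimensional, vanishes unless $\la\le\mu$, and is $k$ for $\la=\mu$. Any object $Y$ in the subcategory it generates is an iterated extension of objects $M_\la\otimes X_\la$, one for each $\la$. We say $Y$ is \emph{built from} those $X_\la$ with $M_\la\ne0$. If there are objects $X'_\mu$ with $\dim\HH(X'_\mu,X_\la)=\delta_{\la\mu}$, then $M_\la$ is a shift of $\HH(X'_\la,Y)$. If $\la$ is minimal with $M_\la\neq0$, then $M_\la=\HH(X_\la,Y)$.

\begin{definition}
A \emph{Koszul functor} is a triangulated functor $K$, from a graded to an ungraded category, with an isomorphism $K\sh1\cong[-1]K$ inducing isomorphisms
\[ \bigoplus_j\Hom(X,Y\sh j[j])\cong\Hom(KX,KY). \]
\end{definition}

The next lemma expresses the uniqueness of mutation, as used by Bezrukavnikov \cite{Be}.

\begin{lemma}\label{mutation}
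Let $K$ be a Koszul functor, and let $(X_\la)$, $(Y_\la)$ be exceptional families in its source and target, for the same poset. Suppose that each $Z_\la$ is built from one unshifted copy of $X_\la$ and from $X_\mu$ with $\mu>\la$, and that $KZ_\la$ is built in the same way from $Y_\la$ and the $Y_\mu$. Then $KX_\la\cong Y_\la$.
\end{lemma}
\begin{proof}
By triangularity, the three families $(KX_\mu)$, $(KZ_\mu)$, $(Y_\mu)$, for $\mu>\la$, generate the same subcategory $\mathcal E$. Both $KX_\la$ and $Y_\la$ are left orthogonal to $\mathcal E$, and map to $KZ_\la$ with cone in $\mathcal E$. These properties determine an object up to isomorphism.
\end{proof}

A positively graded quasi-hereditary algebra, semisimple in degree zero, is \emph{standard Koszul} if its left and right standard modules have linear projective resolutions. In finite dimension such an algebra is Koszul, and its Koszul dual is standard Koszul for the opposite order \cite{ADL}.

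\section{Definitions}

Let $k[y]=k[y_1,\ldots,y_w]$. For a wall $\varphi=x_a-\theta_s$ or $x_a-x_b-1$, put $y_\varphi=y_a$ or $y_a-y_b$ respectively.

\begin{definition}
The objects of the category $T$ are the chambers. Its morphisms are the operators on $k[y]$ generated by
\begin{itemize}
\item $y_a:C\to C$, of degree $2$, and $\sigma:C\to\sigma C$ for $\sigma\in\GS$, of degree $0$;
\item for $C,C'$ adjacent across a wall $\varphi$ which is positive on $C'$, the operators $y_\varphi:C\to C'$ and $1:C'\to C$, each of degree $1$;
\item for $C,C'$ adjacent across the mirror $x_a=x_b$, the divided difference $(y_a-y_b)^{-1}(1-(ab)):C\to C'$, of degree $-2$.
\end{itemize}
Let $T_\theta$ be the full subcategory of $\theta$-chambers. The \emph{chamber algebra} $V_\theta$ is the quotient of $T_\theta$ by the ideal generated by the left-unbounded chambers.
\end{definition}

The grading is well defined: an operator $C\to C'$ which raises the degrees of polynomials by $j$ has degree $2j+n(C)-n(C')$, where $n(C)$ counts the walls positive on $C$. We put $P(C)=T(C,-)$. For a point $u$ with stabiliser $\GS_u$, the same definition applied to $\GS_u$ and the hyperplanes through $u$ gives a subcategory $R_u$ of $T$, whose objects are the chambers at $u$.

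Let $\epsilon_C$ be the product of the $y_\varphi$ over the walls positive on $C$. For a morphism $f=\sum f_\sigma\sigma:C\to C'$, written in $k(y)\rtimes\GS$, put
\[ \omega(f)=\epsilon_C\Big(\sum\operatorname{sgn}(\sigma)\sigma^{-1}f_\sigma\Big)\epsilon_{C'}^{-1}. \]
This reverses each generator, up to sign. So $\omega$ is a graded anti-automorphism of $T$, $R_u$ and $V_\theta$, fixing the objects.

For each pair of chambers choose a minimal gallery from $C$ to $C'$, and let $\psi(C,C')$ be the composite along it. Its degree is $d(C,C')$. The following is a form of Webster's basis theorem \cite[\S2.2]{W2}; we give a proof in the manner of \cite{GKV}.

\begin{lemma}\label{basis}
For any choice of galleries, the operators $\psi(\sigma C,C')\sigma$, $\sigma\in\GS$, form a basis of $T(C,C')$ as a left or right $k[y]$-module. The same holds over $\Z$, and for $R_u$ with $\GS_u$ in place of $\GS$.
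\end{lemma}
\begin{proof}
Work first over $\Z[h,z_s]$, replacing the forms $y_\varphi$ by $y_a-z_s$ and $y_a-y_b-h$. Let $E(C,C')$ be the product of these over the walls negative on $C$ and positive on $C'$. Let $\delta(C,C')$ be the product of the $y_a-y_b$ over the separating mirrors, and let $\ell(C,C')$ be their number.

Let $\mathcal N(C,C')$ consist of the elements $\sum f_\sigma\sigma$ of the nil-Hecke ring such that $E(\sigma C,C')$ divides the numerator of $f_\sigma$, for all $\sigma$. These spaces contain the generators. They are closed under composition, because $E(C,C'')$ divides $E(C,C')E(C',C'')$.

In $\psi(\sigma C,C')\sigma$ the coefficient of $\sigma$ is $\pm E(\sigma C,C')/\delta(\sigma C,C')$, and any other $\rho$ which occurs has $\ell(\rho C,C')<\ell(\sigma C,C')$. Given $f\in\mathcal N(C,C')$, take $\sigma$ with $f_\sigma\ne0$ and $\ell(\sigma C,C')$ maximal. By the basis theorem for the nil-Hecke ring, $\delta(\sigma C,C')f_\sigma$ is a polynomial. It is divisible by $E(\sigma C,C')$, so we may subtract a multiple of $\psi(\sigma C,C')\sigma$ to remove this term. By induction our operators span.

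Now put $h=z_s=0$ and pass to $k$. The operators still span, and they are independent because their leading coefficients are still nonzero.
\end{proof}

For a chamber $D$, let $\pi D$ be the chamber at $u$ which lies on the same side as $D$ of every hyperplane through $u$.

\begin{lemma}\label{induction}
The functor $\Ind_u=T\otimes_{R_u}-$ is exact, and
\[ (\Ind_uM)(D)=\bigoplus_{\sigma\in\GS_u\backslash\GS}M(\pi\sigma D)\sh{d(\pi\sigma D,\sigma D)}. \]
The same holds for induction from $R_{u'}$ to $R_u$, when $u'$ is near $u$.
\end{lemma}
\begin{proof}
A minimal gallery from a chamber at $u$ to $\pi\sigma D$, followed by one from $\pi\sigma D$ to $\sigma D$, is minimal. So by Lemma~\ref{basis}, composition with the morphisms $\sigma^{-1}\psi(\pi\sigma D,\sigma D)$ identifies $T(-,D)$, as a right $R_u$-module, with the sum of the shifted projective modules $R_u(-,\pi\sigma D)$.
\end{proof}

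\section{Highest weight categories}

\subsection{Structure around a vertex}

\begin{lemma}\label{levelone}
Let $u$ be integral. The quotient of $R_u$ by the unsteady chambers is zero unless $u\in\GS u_\la(\theta)$ for some $\la$. For $u=u_\la(\theta)$, its nonzero objects are the $\GS_u$-translates of $C_\la$, and their endomorphism ring is $k$.
\end{lemma}
\begin{proof}
Draw a strand labelled $(s(a),c_a)$ at position $\xi_a$. The generators of $R_u$ become the operators in the faithful polynomial representation of Webster's algebra for a union of quivers of type $A_\infty$, each with one red strand at vertex $0$ \cite[\S2.2]{W2}. The quotient is therefore Morita equivalent to a tensor product of level one cyclotomic KLR algebras \cite[Theorem 2.8]{W1}. Each factor is zero, or is a matrix algebra whose diagonal matrix units are the residue sequences of the standard tableaux with the given contents (\cite[\S5]{BK}, \cite[\S2.4]{Ma}). Standard tableaux correspond precisely to the orderings of the $\xi_a$ which occur in $\Gamma_\la$.
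\end{proof}

Thus for $u=u_\la(\theta)$ there is an $R_u$-module $L_\la$, equal to $k$ on the translates of $C_\la$ and zero elsewhere. The $y_a$ act on it as zero.

The map $\xi\mapsto-\xi$ lifts to an automorphism $f\mapsto\epsilon_{C'}^{-1}f\epsilon_C$ of $R_u$, where the products are now taken over walls through $u$. So there is a similar module $\bar L_\la$ attached to $\bar\Gamma_\la$. The arguments which follow all have \emph{opposite} versions, in which left and right, and barred and unbarred symbols, are interchanged.

Let $\DD$ be the duality on bounded complexes of finitely generated projective modules which is induced by $\omega$. It takes $P(C)\sh j$ to $P(C)\sh{-j}$, and it commutes with induction.

\begin{proposition}\label{resolution}
The module $L_\la$ has a finite resolution by sums of shifted modules $R_u(D,-)$. The term in homological degree zero is $R_u(C_\la,-)$, and all the other chambers $D$ are unsteady. Moreover $\DD L_\la\cong\bar L_\la\sh{-w}[-w]$.
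\end{proposition}
\begin{proof}
We use induction on $w$, the case $w=0$ being trivial. Let $\mu$ be obtained by removing a box $a$, of content $c$. Let $u^\pm$ be obtained from $u$ by a small increase or decrease of $x_a$. Then $R_{u^\pm}=R_{u_\mu}\otimes k[y_a]$. Let $M^\pm$ be the $R_u$-module induced from the $R_{u^\pm}$-module $L_\mu\otimes k[y_a]$. We claim there is an exact sequence, of the kind introduced by Kang and Kashiwara \cite{KK},
\begin{equation}\label{ses} 0\to M^-\sh1\to M^+\to L_\la\to0. \end{equation}

The element $\sum y_b$ is central. By Lemma~\ref{induction}, both $M^+(D)$ and $M^-(D)$ are free over $k[\sum y_b]$, with one generator for each $b\in\GS_ua$ such that deleting the coordinate $\xi_b$ takes $D$ into a translate of $\Gamma_\mu$.

If $D$ is at $u^-$, then only $b=a$ can contribute. Hence, by Lemma~\ref{levelone}, the restriction of $M^+$ to $R_{u^-}$ is $L_\mu\otimes k[y_a]\sh d$. Counting the hyperplanes through $u$ which involve $a$, we find
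\[ d=\delta_{c,0}+n_{c-1}+n_{c+1}-2n_c, \]
where $n_j$ is the number of boxes of content $j$ in $\mu^{s(a)}$. This is the number of addable boxes of content $c$ minus the number of removable ones, so $d=1$. By adjunction $\Hom(M^-\sh1,M^+)$ is one dimensional, and a nonzero element is surjective on the chambers at $u^-$.

An unsteady chamber on which $M^+$ is nonzero is a translate of a chamber at $u^-$, since its negative coordinate must be the deleted one. So the cokernel vanishes on unsteady chambers. It is generated by one element at $C_\la$, and it maps onto $L_\la$, so it equals $L_\la$. A map between free $k[\sum y_b]$-modules of equal rank with finite dimensional cokernel is injective. This proves \eqref{ses}.

Inducing the resolution of $L_\mu$ in both ways, and taking a mapping cone, we obtain the required resolution. By induction $\DD M^\pm=\bar M^\pm\sh{1-w}[1-w]$, where $\bar M^\pm$ is induced from $\bar L_\mu\otimes k[y_a]$ at $u^\pm$. So $(\DD L_\la)\sh w[w]$ is the cone of a nonzero map $\bar M^+\sh1\to\bar M^-$. By the opposite of \eqref{ses} such a map is unique up to a scalar, and its cone is $\bar L_\la$.
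\end{proof}

\subsection{Standard modules}
Define $T$-modules
\[ \Delta(\la)=\Ind_{u_\la(\theta)}L_\la,\qquad\bar\Delta(\la)=\Ind_{u_\la(\theta)}\bar L_\la. \]
By Lemma~\ref{induction},
\begin{equation}\label{character}
\dim_q\Delta(\la)(D)=\sum_{\sigma\in\GS,\ \sigma D\subset\Gamma_\la}q^{d(C_\la,\sigma D)}.
\end{equation}
We regard these modules as objects of the homotopy category $\CK$ of bounded complexes of finitely generated projective $T$-modules. There $\DD\Delta(\la)=\bar\Delta(\la)\sh{-w}[-w]$.

Let $\CU$ be the subcategory generated by the $P(C)$ with $C$ left-unbounded. By \eqref{character} and duality,
\begin{equation}\label{perp} \HH(\CU,\Delta(\la))=0=\HH(\bar\Delta(\la),\CU). \end{equation}

Let $\theta'$ be a second generic point, possibly equal to $\theta$. We put primes on the objects and the order attached to it.

\begin{lemma}\label{orth}
Each of the following spaces is one dimensional if $\la=\mu$, and is zero unless both inequalities beside it hold.
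\[ \begin{array}{llll}
\text{\rm(a)}&\HH(\Delta'(\mu),\Delta(\la))&\la\le\mu,&\la\le'\mu;\\
\text{\rm(b)}&\HH(\bar\Delta'(\mu),\Delta(\la))&\la\ge\mu,&\la\le'\mu;\\
\text{\rm(c)}&\HH(\Delta'(\mu),\bar\Delta(\la))&\la\le\mu,&\la\ge'\mu;\\
\text{\rm(d)}&\HH(\bar\Delta'(\mu),\bar\Delta(\la))&\la\ge\mu,&\la\ge'\mu.
\end{array} \]
For $\la=\mu$, the space {\rm(a)} is spanned by a map $\Delta'(\la)\sh{d_\la}\to\Delta(\la)$, where $d_\la=d(C_\la,C'_\la)$.
\end{lemma}
\begin{proof}
In (a) and (b) the first argument is a complex of projectives attached to chambers $D$ at $u_\mu(\theta')$. Suppose that $\sigma D\subset\Gamma_\la$. Then the functions $\xi_a$ belonging to $\la$ are nonnegative at $\sigma u_\mu(\theta')$, and their sum there is $c_{\theta'}(\mu)-c_{\theta'}(\la)$. So either $\la<'\mu$, or $\sigma u_\mu(\theta')=u_\la(\theta')$. In the second case $\mu=\la$ and $\sigma D=C'_\la$, and $\Delta(\la)(D)=k\sh{d_\la}$. By Proposition~\ref{resolution}, such a chamber $D$ occurs exactly once in the complexes representing $\Delta'(\la)$ and $\DD\Delta'(\la)$.

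This gives the second inequality, and the statements for $\la=\mu$, in (a) and (b). The opposite argument does the same for (c) and (d). The first inequalities follow from the second ones, on applying $\DD$ and exchanging $\theta$ with $\theta'$.
\end{proof}

Taking $\theta'=\theta$, we see that the $\Delta(\la)$ form an exceptional family, as do the $\bar\Delta(\la)$ for the reverse order, and that each family computes multiplicities for the other. Let $\CD_\theta$ and $\bar\CD_\theta$ be the subcategories they generate. Let $\CK_\theta$ and $\CU_\theta$ be generated by the projectives of all $\theta$-chambers, and of the left-unbounded ones, respectively. By restriction we also view $\CK_\theta$ as the category of perfect complexes over $T_\theta$.

\begin{theorem}\label{hw}
Every $X\in\CK_\theta$ lies in a triangle $U\to X\to X'$, with $U\in\CU_\theta$ and $X'\in\CD_\theta$. The algebra $V_\theta$ is finite dimensional and quasi-hereditary, for the order opposite to $\le_\theta$, with standard modules $\Delta(\la)$. Its bounded derived category of finite dimensional graded modules is $\CD_\theta$.
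\end{theorem}
\begin{proof}
By \eqref{perp}, for the first claim it is enough to show that $\CU_\theta$ and $\CD_\theta$ together generate $P(C)$, for each $\theta$-chamber $C$. We use induction on the infimum of $\sum x_a$ over $C$, in the slice. If this is $-\infty$ there is nothing to prove. Otherwise it is attained at a vertex $u$, and every unsteady chamber at $u$ has a smaller infimum. By Lemma~\ref{levelone}, either $P(C)$ is a summand of a sum of shifted projectives of such chambers, or $C$ is a translate of some $C_\la$ and Proposition~\ref{resolution} applies.

Take $X=P(C)$. The multiplicity space of $\Delta(\la)$ in $X'$ is
\[ \HH(\DD\Delta(\la),P(C))=\HH(P(C),\Delta(\la))=\Delta(\la)(C), \]
which lies in homological degree zero. So $X'$ is a finite dimensional module filtered by shifts of the $\Delta(\la)$. For any $V_\theta$-module $M$ we have $\Ext^*_{T_\theta}(X',M)=M(C)$. Therefore $X'=V_\theta(C,-)$, and $\CD_\theta$ is the category of perfect complexes over $V_\theta$.

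The module $\Delta(\la)$ is generated by the one dimensional space $\Delta(\la)(C_\la)$, so it has a simple head $L(\la)$. We have seen that $\Delta(\la)(C_\mu)=0$ unless $\la\le\mu$. Hence the other composition factors of $\Delta(\la)$ have labels greater than $\la$, and the other sections in the filtration of $V_\theta(C_\la,-)$ have labels less than $\la$. So $V_\theta$ is quasi-hereditary, and in particular has finite global dimension.
\end{proof}

The dual of $L(\la)$ under $\omega$ is simple, has the same support, and takes the value $k$ at $C_\la$. It is therefore $L(\la)$ again. Thus $\dim_qL(\la)(C)$ is \emph{palindromic}, that is, invariant under $q\mapsto q^{-1}$.

We call $X\in\CD_\theta$ \emph{compact} if its cohomology vanishes on the right-unbounded $\theta$-chambers. By the opposite of Theorem~\ref{hw}, this means that $X\in\CD_\theta\cap\bar\CD_\theta$.

\section{Derived equivalences}

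The next theorem holds over any field. Compare \cite[Theorem B]{W3}.

\begin{theorem}\label{cross}
Restriction from $T$ to $T_{\theta'}$ gives an equivalence $F:\CD_\theta\to\CD_{\theta'}$, which takes compact objects to compact objects. The object $F\Delta(\la)$ is built from one copy of $\Delta'(\la)\sh{d_\la}$, and from $\Delta'(\mu)$ with $\mu>'\la$.
\end{theorem}
\begin{proof}
The restriction of $\Delta(\la)$ is a finite dimensional $V_{\theta'}$-module, so $F$ maps $\CD_\theta$ to $\CD_{\theta'}$. Likewise it maps $\bar\CD_\theta$ to $\bar\CD_{\theta'}$, and hence preserves compactness. For $Y\in\CK_{\theta'}$ we have $\Hom(Y,FX)=\Hom_\CK(Y,X)$. The last assertion now follows from (b) and (a) of Lemma~\ref{orth}. It shows that the image of $F$ generates $\CD_{\theta'}$, so it remains to prove that $F$ is fully faithful.

Applying $\DD$ to Theorem~\ref{hw}, we place each $X\in\CD_\theta$ in a triangle $\bar X\to X\to U$, with $\bar X\in\bar\CD_\theta$ and $U\in\CU_\theta$. The object $FU$ lies in $\CK_{\theta'}$ and is right orthogonal to $\bar\CD_{\theta'}$, by \eqref{perp}. So it lies in $\CU_{\theta'}$. It is therefore enough to show that
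\[ F:\HH(\bar\Delta(\mu),\Delta(\la))\longrightarrow H:=\HH(F\bar\Delta(\mu),\Delta(\la)) \]
is bijective. We compute $H$ in two ways.

By (c), the object $F\bar\Delta(\mu)$ is built from $\bar\Delta'(\nu)$ with $\mu\le\nu$. So by (b), $H\ne0$ implies $\mu\le\la$. By (d), modulo $\CU_{\theta'}$ the same object is built from one copy of $\Delta'(\mu)$ and from $\Delta'(\nu)$ with $\nu<\mu$. So by (a), $H\ne0$ implies $\la\le\mu$, and $\dim H=1$ when $\la=\mu$. Thus $\dim H=\delta_{\la\mu}$.

Finally, let $g:\DD\Delta(\la)\to\Delta(\la)$ be nonzero. Modulo $\CU_\theta$ its cone is built from $\Delta(\nu)$ with $\nu<\la$, so it is right orthogonal to $F\DD\Delta(\la)$. Composition with $Fg$ is therefore injective on the endomorphisms of $F\DD\Delta(\la)$, and $Fg\ne0$.
\end{proof}

\section{Blocks of Schur algebras}

\subsection{Wreath products}
Assume that $w!$ is invertible in $k$. Let $I=\{0,\ldots,n-1\}$, and let $\theta$ be \emph{sparse}, meaning that $\theta_{s+1}-\theta_s>10w$. The marks cut $\R$ into intervals $J_{-1},\ldots,J_{n-1}$, where $J_s$ has left endpoint $\theta_s$. Let $\tilde\Pi$ and $\Pi$ be the algebras $T_\theta$ and $V_\theta$ in weight one, and let $\Delta_s$ be the standard $\Pi$-modules. For modules $M_s$ over an algebra $A$, we write $M^\wr(\la)$ for the $A\wr\GS$-module induced from $\bigotimes_sM_s^{\otimes|\la^s|}\otimes S^{\la^s}$, where $S^{\la^s}$ is a Specht module. The algebra $\Pi\wr\GS$ is quasi-hereditary, with standard modules $\Delta^\wr(\la)$ and simple modules $L^\wr(\la)$ \cite{CTa2}.

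\begin{proposition}\label{wreath}
There is a graded Morita equivalence between $V_\theta$ and $\Pi\wr\GS$, taking $\Delta(\la)$ to $\Delta^\wr(\la)$. The module $L(\la)$ is compact if and only if $\la^{n-1}$ is empty.
\end{proposition}
\begin{proof}
Call a $\theta$-chamber \emph{spread} if $|x_a-x_b|>1$ on it, for all $a\neq b$. To exchange two neighbouring coordinates within an interval we cross a wall, a mirror and a wall, and the resulting operator is $\pm(1-(ab))$. So the identity operator is an isomorphism between the two spread chambers. It follows that the full subcategory of spread chambers contains $\tilde\Pi\wr\GS$, with some objects repeated. By Lemma~\ref{basis} the graded dimensions agree, so the two are equivalent.

The corresponding truncation of $V_\theta$ is a quotient of $\Pi\wr\GS$. For spread $D$, the sum \eqref{character} runs over the standard fillings of $\la$ by the coordinates in which the entries of $\la^s$ exceed $\theta_s$. So $\dim\Delta(\la)(D)=\dim\Delta^\wr(\la)(D)$. By reciprocity the truncation is all of $\Pi\wr\GS$. It has $|\Lambda|$ simple modules, and hence is Morita equivalent to $V_\theta$.

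Now $L(\la)$ corresponds to some $L^\wr(\mu)$, with no shift, since its dimensions are palindromic. Let $D$ be a chamber whose coordinates form tight clusters, far from the marks and from each other, with one cluster in $J_s$ for each column of $\mu^s$. The column antisymmetriser of $\mu$ is a Vandermonde product times a product of divided differences, and so factors through $D$. It does not annihilate $L^\wr(\mu)$. Therefore a translate of $D$ lies in $\Gamma_\la$.

This places the boxes of $\la^s$ in intervals $J_t$ with $t\ge s$, with no two boxes of a row in one cluster. So either $\sum s|\mu^s|>\sum s|\la^s|$, or each $\mu^s$ has the size of $\la^s$ and dominates it. A permutation of a finite poset which lowers no element is the identity, so $\mu=\la$.

The module $\Delta^\wr(\la)$ is the largest one with head $L^\wr(\la)$ which vanishes on all $J_{s_1}\times\cdots\times J_{s_w}$ with $\sum s_a<\sum s|\la^s|$. It therefore maps onto $\Delta(\la)$, and the dimensions agree.

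If $\la^{n-1}$ is nonempty, then $L(\la)$ is nonzero on a right-unbounded spread chamber. If it is empty, then by the opposite of the first two paragraphs $L^\wr(\la)$ is the restriction of a simple $T_\theta$-module vanishing on all right-unbounded chambers. A simple module is determined by a nonzero restriction, so this module is $L(\la)$.
\end{proof}

Let $Z$ be the extended zigzag algebra on the vertices $0,\ldots,n-1$. Thus paths of length two between distinct vertices vanish, the two loops at each inner vertex agree, and the loop at $n-1$ vanishes. Its truncation $Z'$ to the vertices $s<n-1$ is symmetric, with form in degree $2$. The algebra $Z$ is Koszul, with dual $\Pi$. Its costandard module $\nabla_s$ has a linear injective resolution $I_s\to\cdots\to I_{n-1}$, and is Koszul dual to $\Delta_s$.

By the K\"unneth formula, the Koszul dual of $Z\wr\GS$ is $\Pi\wr\GS$, formed with the sign rule for graded tensor products. The signs disappear if we first shift the simple and costandard $Z$-modules at vertex $s$ by $[-s]$, since all the extensions involved then have even degree. Now $(\nabla_s[-s])^{\otimes m}$ is a shift of $\nabla_s^{\otimes m}\otimes\operatorname{sgn}^s$. Let $\la^\dagger$ be obtained from $\la$ by transposing the components with $s$ odd. The equivalence of \cite[Theorem 2.12.6]{BGS}, followed by forgetting the grading, thus gives a Koszul functor
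\begin{equation}\label{base}
K:\CD_\theta\to D^b(Z\wr\GS),\qquad K\Delta(\la)=\nabla^\wr(\la^\dagger).
\end{equation}
It takes $L(\la)$ to an indecomposable injective module, which is projective exactly when $\la^{n-1}$ is empty. Write $\CP$ for the subcategory of a derived category generated by the projective-injective modules. By Proposition~\ref{wreath}, an object $X$ is compact if and only if $KX\in\CP$.

\subsection{Reflections}
For the rest of this section, $k$ is algebraically closed of characteristic $p>w$. Let $S_\kappa$ be the block with core $\kappa$ of the Schur algebra $S(r,r)$, where $r=|\kappa|+pw$. Let $I$ index the runners, and put $\theta_s=q_s/p$. We identify $\la\in\Lambda$ with the partition whose beads lie at the positions $q_s+p(\la^s_j-j)$. The sum of the contents of this partition is $p^2c_\theta(\la)$ plus a constant, so $\le_\theta$ refines the dominance order. The costandard modules $\nabla(\la)$ of $S_\kappa$ thus form an exceptional family for $\le_\theta$. We write $W(\la)$ for the Weyl modules.

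Suppose that $q_t=q_s+1+pm$, with $m\ne0$. Exchanging these adjacent runners gives a core $\kappa'$, with $q'_s=q_s+1$ and $q'_t=q_t-1$. The exchange preserves the labels $\la$, and any two cores are joined by a sequence of such \emph{reflections}. Moving a bead between the two runners adds or removes a box of a fixed residue $i$.

\begin{lemma}\label{shift}
For a reflection, $d_\la$ is the smaller of the numbers of addable and removable $i$-boxes of the partition $\la$.
\end{lemma}
\begin{proof}
The claim is symmetric in $\kappa$ and $\kappa'$, so let $m>0$. On the segment from $\theta$ to $\theta'$, the only difference of marks to pass through an integer is $\theta_t-\theta_s$, which passes through $m$. Let $a_j$ count the boxes of content $j$ in $\la^s$, and $b_j$ those of content $j-m$ in $\la^t$. Counting separating hyperplanes gives
\[ d_\la=a_m+b_0+\sum_j(a_jb_{j+1}+a_{j+1}b_j-2a_jb_j). \]
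The numbers of beads at positions $q_s+pj$ and $q_s+pj+1$ are $1_{j<0}+a_j-a_{j+1}$ and $1_{j<m}+b_j-b_{j+1}$. So the number of addable $i$-boxes is
\[ \sum_j(1_{j<0}+a_j-a_{j+1})(1_{j\ge m}-b_j+b_{j+1})=d_\la, \]
and the number of removable ones is $d_\la+m$.
\end{proof}

We shall use two known results about these blocks.

\smallskip
\noindent\textbf{Rouquier blocks} (Chuang--Kessar \cite{CK}, Chuang--Tan \cite{CTa1}). If each runner of $\kappa$ carries at least $w-1$ more beads than the one before, then $S_\kappa$ is Morita equivalent to $Z\wr\GS$, with $n=p$, in such a way that $\nabla(\la)$ corresponds to $\nabla^\wr(\la^\dagger)$. (Transposing the even components instead amounts to a twist by the sign character.)

\smallskip
\noindent\textbf{Rickard complexes} (Chuang--Rouquier \cite[Theorem 6.4]{CR}, Losev \cite[\S\S4, 5, 7]{Lo}). The Rickard complex $\Theta$, formed from divided powers of $i$-induction and $i$-restriction, is an equivalence $D^b(S_\kappa)\to D^b(S_{\kappa'})$. We take the version whose differentials are units of adjunction, and which begins in degree zero. Partitions related by adding and removing $i$-boxes form a \emph{family}. The category of polynomial representations has a filtration, compatible with these functors and with the highest weight structure, whose subquotients correspond to the families. On each subquotient $\Theta$ is Ringel duality: it takes $W(\la)$ to $\nabla'(\la)[-d]$, where $d$ is the smaller of the numbers of addable and removable $i$-boxes.

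\begin{lemma}\label{rickard}
The object $\Theta\nabla(\la)$ is built from one copy of $\nabla'(\la)[-d_\la]$, and from $\nabla'(\mu)$ with $\mu>'\la$. Both $\Theta$ and $\Theta^{-1}$ preserve $\CP$.
\end{lemma}
\begin{proof}
The terms of $\Theta\nabla(\la)$ are filtered by costandard modules from the family of $\la$. The quotient functor is fully faithful on the subcategory which these generate. So for $\mu$ in this family we may compute in the subquotient, where Lemma~\ref{shift} gives
\[ \HH(\nabla'(\mu)[-d_\la],\Theta\nabla(\la))=\HH(W(\mu),\nabla(\la)). \]
This is $k$ if $\mu=\la$, and zero otherwise. Apply this to a minimal $\mu$ for which $\nabla'(\mu)$ occurs. The last claim holds because $\Theta$ and $\Theta^{-1}$ are complexes of functors with exact left and right adjoints.
\end{proof}

\subsection{The duality}

\begin{theorem}\label{duality}
Let $p>w$. For every $p$-core $\kappa$ there is a Koszul functor
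\[ K:\CD_\theta=D^b(V_\theta\text{\rm-gmod})\longrightarrow D^b(S_\kappa\text{\rm-mod}) \]
such that $K\Delta(\la)\cong\nabla(\la)$ for all $\la$, and such that $X$ is compact whenever $KX\in\CP$.
\end{theorem}
\begin{proof}
For a Rouquier core with $\theta$ sparse, take the functor \eqref{base}. Suppose that $K$ exists for $\kappa$, and let $\kappa'$ be a reflection of $\kappa$. Put $K'=\Theta KF^{-1}$. This is a Koszul functor, and it takes $F\Delta(\la)\sh{-d_\la}$ to $\Theta\nabla(\la)[d_\la]$. By Theorem~\ref{cross} and Lemma~\ref{rickard}, these objects satisfy the hypotheses of Lemma~\ref{mutation}. So $K'\Delta'(\la)\cong\nabla'(\la)$.

If $K'X\in\CP$, then $KF^{-1}X\in\CP$. So $F^{-1}X$ is compact, and therefore so is $X$.
\end{proof}

\begin{remark}\label{morita}
Injective $S_\kappa$-modules are obtained from costandard modules by iterated universal extensions. Each extension lifts along $K$, because $\Ext^1(KX,KY)=\bigoplus_j\Hom(X,Y\sh j[j+1])$. Carrying out the construction in $\CD_\theta$ gives a complex $Y$ such that $S_\kappa$ is Morita equivalent to $\bigoplus_j\Hom(Y,Y\sh j[j])$. Tensor space is a faithful projective-injective module for the Schur algebra, so $B_\kappa$ is Morita equivalent to the endomorphism algebra of the projective-injective $S_\kappa$-modules. Thus the arrangement determines both blocks, for every $p>w$.
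\end{remark}

\section{Standard Koszulity}

We return to arbitrary $I$ and $\theta$. The point of the next lemma is that the bound does not involve them.

\begin{lemma}\label{bound}
In characteristic $p>N(w)$, the graded decomposition numbers of $V_\theta$ are the same as in characteristic zero.
\end{lemma}
\begin{proof}
By \eqref{character} and unitriangularity, it is enough to compare the dimensions of the spaces $L(\la)(C)_j$. Let $\chi$ be the character by which $T(C_\la,C_\la)$ acts on $\Delta(\la)(C_\la)$. Then $\dim L(\la)(C)_j$ is the rank of the matrix $(\chi(gf))$, where $f:C_\la\to C$ and $g:C\to C_\la$ run over the basis elements of Lemma~\ref{basis} of degrees $j$ and $-j$. Since $L_\la$ and $\Delta(\la)$ are defined over $\Z$, this is the reduction of an integer matrix, with at most $w!$ rows and columns.

We bound its entries. The operator $gf$ on $\mathbb Q[y]$ preserves degrees. It is a product of permutations, at most $w(w-1)$ divided differences, and therefore at most $w(w-1)$ linear forms $y_\varphi$. It commutes with symmetric polynomials, over which $\mathbb Q[y]$ is generated in degrees at most $\binom w2$. So its minimal polynomial is that of its restriction to these degrees, and $\chi(gf)$ is an eigenvalue of the restriction.

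Use the $\ell^1$ norm on coefficients. All intermediate polynomials have degree at most $\frac32w^2$, so each divided difference has norm at most $\frac32w^2$. Each linear form has norm at most $2$. Hence $|\chi(gf)|\le(3w^2)^{w(w-1)}$, and every minor has absolute value at most
\[ \big(w!\,(3w^2)^{w(w-1)}\big)^{w!}\le N(w). \]
So no nonzero minor vanishes modulo $p$.
\end{proof}

Call a graded algebra \emph{positive} if its simple modules can be shifted to have palindromic dimensions, and the basic algebra formed from their projective covers is then positively graded and semisimple in degree zero.

\begin{lemma}\label{positive}
In characteristic zero or $p>N(w)$, the algebras $V_\theta$ and $T_\theta$ are positive.
\end{lemma}
\begin{proof}
The walls positive on a $\theta$-chamber $C$ index weight vectors spanning a subspace $M_C$ of $\mathfrak{gl}_w\oplus(\mathbb C^w)^I$, stable under a Borel subgroup $B$ of $GL_w$. In characteristic zero, $T_\theta$ is the equivariant Ext algebra of the direct images of the constant perverse sheaves on the smooth varieties $GL_w\times^BM_C$ \cite[Theorem B]{W2}. By the decomposition theorem and relative hard Lefschetz, these are sums of shifts of simple perverse sheaves, with palindromic multiplicities. So $T_\theta$ and its quotient $V_\theta$ are positive. By Lemma~\ref{bound} and reciprocity, $V_\theta$ is also positive for $p>N(w)$.

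Now add $n$ marks far to the left of $\theta$, obtaining $\theta^+$. By Lemma~\ref{basis}, $T_\theta$ is a full subcategory of $T_{\theta^+}$. By \eqref{growth}, the kernel of $T_\theta\to V_{\theta^+}$ lies in degrees at least $2n-2w(w-1)$, and hence in the graded radical when $n$ is large. Positivity involves only finitely many degrees of $T_\theta$, so it is inherited from $V_{\theta^+}$ for large $n$.
\end{proof}

\begin{theorem}\label{Vkoszul}
In characteristic zero or $p>N(w)$, the basic algebra of $V_\theta$ is standard Koszul.
\end{theorem}
\begin{proof}
Both $\Delta(\la)$ and $\bar\Delta(\la)$ are generated by their value at one chamber, which is $k$ in degree zero. So their heads are the simple $T_\theta$-modules with palindromic dimensions, unshifted.

Suppose that a normalised indecomposable projective occurs with shift $\sh j$ in the $i$th term of the minimal resolution of $\Delta(\la)$ over $T_\theta$. Positivity gives $j\ge i$. Applying $\DD$ and Proposition~\ref{resolution}, we find the shift $\sh{w-j}$ in the $(w-i)$th term of the minimal resolution of $\bar\Delta(\la)$. So $w-j\ge w-i$, and $j=i$.

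The functor $V_\theta\otimes_{T_\theta}-$ on $\CK_\theta$ is the projection to $\CD_\theta$ of Theorem~\ref{hw}. It therefore turns this resolution into a linear resolution of $\Delta(\la)$ over $V_\theta$. For right modules, apply $\omega$.
\end{proof}

\begin{theorem}\label{Skoszul}
Let $p>N(w)$. The functor $K$ takes the projective cover $P(\la)$ of $L(\la)$ to the simple module $L_S(\la)$ of $S_\kappa$, and takes $L(\la)$ to the injective hull of $L_S(\la)$. The basic algebras of $S_\kappa$ and $V_\theta$ are standard Koszul, and Koszul dual to each other. In particular,
\[ \dim\Ext^j_{S_\kappa}(L_S(\la),\nabla(\mu))=[\Delta(\mu):L(\la)\sh j], \]
and the right hand side may be computed in characteristic zero.
\end{theorem}
\begin{proof}
Let $E=KP(\la)$. Since $K$ is a Koszul functor, $\Hom(E,\nabla(\mu)[j])$ has dimension $[\Delta(\mu):L(\la)\sh j]$. By reciprocity this is also the multiplicity of $\Delta(\mu)\sh j$ in $P(\la)$, and hence the dimension of $\Hom(W(\mu),E[j])$.

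By positivity, these numbers vanish for $j<0$, so $E$ is a module. For $j=0$ they equal $\delta_{\la\mu}$, so the head and socle of $E$ are $L_S(\la)$. The class of $E$ is $[\nabla(\la)]$ plus lower terms, so this composition factor occurs once, and $E=L_S(\la)$.

It follows that $\HH(L_S(\mu),KL(\la))$ is $k$, in degree zero, if $\mu=\la$, and vanishes otherwise. So $KL(\la)$ is the injective hull. The endomorphism algebra of the sum of these injectives is $\bigoplus_j\Ext^j(L,L\sh j)$, where $L=\bigoplus L(\la)$. This is the Koszul dual of the basic algebra of $V_\theta$, and we conclude by Theorem~\ref{Vkoszul} and \cite{ADL}.
\end{proof}

\section{Symmetry}

In this section $p>N(w)$.

\begin{lemma}\label{form}
If $X\in\CD_\theta$ is compact, then the graded algebra $\bigoplus_j\Hom(X,X\sh j[j])$ has a symmetrising form supported in degree $2w$.
\end{lemma}
\begin{proof}
By Theorem~\ref{cross} we may assume that $\theta$ is sparse. Under \eqref{base} our algebra becomes the endomorphism algebra of a graded complex of projective-injective modules, that is, of a graded perfect complex over $Z'\wr\GS$. The algebra $Z'\wr\GS$ is symmetric, with form in degree $2w$. Composing this form with the alternating trace gives a symmetrising form on the endomorphisms of any perfect complex.
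\end{proof}

Let $\tau\subset\R$ be a generic set of marks, without accumulation points and unbounded in both directions. Write it as an increasing union of finite sets $\theta^{(n)}$ of consecutive marks. The arrangement defined by $\tau$ in $\R^w$ is locally finite, and gives a category $T_\tau$ as before. It has no unbounded chambers.

For each $\tau$-tuple $\la$ of partitions of total size $w$, choose a primitive idempotent $e_\la\in T_\tau(C_\la,C_\la)_0$ acting as the identity on $\Delta(\la)(C_\la)$. Put
\[ V_\tau=\bigoplus_{\la,\mu}e_\mu T_\tau(C_\la,C_\mu)e_\la. \]
By \eqref{growth}, a morphism of bounded degree which starts at $C_\la$ can reach only finitely many chambers. So in any given degree, $V_\tau e_\la$ agrees for large $n$ with the corresponding space for the basic algebra of $V_{\theta^{(n)}}$. In particular $V_\tau$ is quadratic.

\begin{definition}
The algebra $\CA_\tau$ is the quadratic dual of $V_\tau$.
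\end{definition}

\begin{theorem}\label{symmetric}
The algebra $\CA_\tau$ is symmetric, standard Koszul, and graded in degrees $0,\ldots,2w$. Its indecomposable projective modules are finite dimensional, of Loewy length $2w+1$.
\end{theorem}
\begin{proof}
Let $A^{(n)}$ be the Koszul dual of the basic algebra of $V_{\theta^{(n)}}$. Within any fixed distance of $\la$, its quiver and relations agree with those of $\CA_\tau$ for large $n$.

By \eqref{growth} and \eqref{character}, for large $n$ the value of $\Delta(\la)$ on a right-unbounded $\theta^{(n)}$-chamber lies in positive degrees. The value of its quotient $L(\la)$ has palindromic dimension, and so is zero. Thus $L(\la)$ is compact. If $e$ is a finite sum of the $e_\la$, Lemma~\ref{form} now shows that $eA^{(n)}e$ has a symmetrising form in degree $2w$, for large $n$. In particular it vanishes in higher degrees.

Take $e$ to include all vertices within distance $2w+1$ of $\la$. We deduce that $\CA_\tau e_\la=A^{(n)}e_\la$ for large $n$, and that this module has top degree $2w$. Its standard filtration involves finitely many vertices, as does any initial segment of the resolution of a standard module. Since each $A^{(n)}$ is standard Koszul, for the order defined by $c_\tau$, so is $\CA_\tau$.

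A symmetrising form in degree $2w$ on $e\CA_\tau e$ is determined by its values on the one dimensional spaces $e_\la(\CA_\tau)_{2w}e_\la$. By symmetry, its value at one end of an arrow determines its value at the other. Exhaust each component of the quiver by finite connected sets, and normalise the forms at one vertex. They are then compatible, and define a symmetrising form on $\CA_\tau$.
\end{proof}

\begin{theorem}\label{conjecture}
Let $B_\kappa$ be a block of weight $w$ of a symmetric group, in characteristic $p>N(w)$. Let $\tau$ be obtained from $\theta=(q_s/p)$ by adding marks at distance more than $3w$ from the interval $[\min\theta,\max\theta]$. Then $B_\kappa$ is Morita equivalent to $e\CA_\tau e$, for a finite sum $e$ of the idempotents $e_\la$.
\end{theorem}
\begin{proof}
By Theorem~\ref{Skoszul}, the sum of the indecomposable projective-injective $S_\kappa$-modules is $KL$, where $L$ is a sum of certain $L(\la)$. By Remark~\ref{morita}, $B_\kappa$ is Morita equivalent to $\bigoplus_j\Hom(L,L\sh j[j])$. By Theorem~\ref{duality}, $L$ is compact.

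For large $n$, $T_\theta$ is the full subcategory of $T_{\theta^{(n)}}$ on the chambers whose coordinates lie between the two innermost new marks. The resulting full embedding $\CK_\theta\to\CK_{\theta^{(n)}}$ takes $\Delta(\mu)$ and $\bar\Delta(\mu)$ to the objects with the same names, since they are given by the same local resolutions.

The image of a summand $L(\la)$ of $L$ is therefore built from these $\Delta(\mu)$, and also from these $\bar\Delta(\mu)$. By \eqref{character} and its opposite, its cohomology is supported on chambers whose coordinates all lie between $\min\theta-w$ and $\max\theta+w$. These belong to $T_\theta$. So the image is $L(\la)$ extended by zero, which is the simple $V_{\theta^{(n)}}$-module labelled by $\la$. Hence
\[ \bigoplus_j\Hom(L,L\sh j[j])=eA^{(n)}e=e\CA_\tau e.\qedhere \]
\end{proof}

We finish by writing down the Cubist part of $\CA_\tau$.

\begin{proposition}\label{generic}
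Let $w\ge2$, and let $C$ be a $\tau$-chamber in which any two coordinates are separated by at least $2w^2$ marks. Then $C$ corresponds to a vertex of the quiver of $\CA_\tau$, with one arrow to each adjacent chamber. The relations starting at $C$ are the following.
\begin{itemize}
\item A path of length two to a chamber $C'\ne C$ is zero, if it is the only such path.
\item If there are two such paths, their sum is zero.
\item For each $v\in k^w$ we have $\sum_\varphi y_\varphi(v)\,\ell_\varphi=0$. Here $\varphi$ runs over the walls bounding $C$, and $\ell_\varphi$ is the path which crosses $\varphi$ and returns.
\end{itemize}
\end{proposition}
\begin{proof}
Let $D$ be at most two walls from $C$. If $d(D,D')\le2$, then by \eqref{growth} no mirror separates $D$ from $D'$. So by Lemma~\ref{basis} the modules $P(D)$ are indecomposable and pairwise non-isomorphic. The morphisms from $C$ of degree one are spanned by the wall crossings. Those of degree two are spanned by the $y_a$, and by one morphism to each chamber two walls away. The two galleries to such a chamber, if both exist, give the same operator, and crossing $\varphi$ and returning gives $y_\varphi$. The stated relations span the annihilator of these relations of $V_\tau$.
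\end{proof}

\section{Open questions}

Theorems~\ref{hw} and~\ref{cross} hold in every characteristic, and the hypothesis $w<p$ enters Theorem~\ref{duality} only at the Rouquier block. Does the duality hold for blocks with nonabelian defect groups? For sparse $\theta$ this would relate $V_\theta$ to the Turner doubles of \cite{EK}.

\bigskip

The number $N(w)$ comes from a crude estimate for determinants. What is the true size of the largest prime for which some $V_\theta$ of weight $w$ fails to be positive?

\bigskip

Is there a presentation of $\CA_\tau$ near the mirrors, as simple as that of Proposition~\ref{generic}?

\begin{thebibliography}{AMRW}
\bibitem[AMRW]{AMRW} P. Achar, S. Makisumi, S. Riche, G. Williamson, \emph{Koszul duality for Kac--Moody groups and characters of tilting modules}, J. Amer. Math. Soc. 32 (2019).
\bibitem[ADL]{ADL} I. \'Agoston, V. Dlab, E. Luk\'acs, \emph{Quasi-hereditary extension algebras}, Algebr. Represent. Theory 6 (2003).
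\bibitem[BGS]{BGS} A. Beilinson, V. Ginzburg, W. Soergel, \emph{Koszul duality patterns in representation theory}, J. Amer. Math. Soc. 9 (1996).
\bibitem[Be]{Be} R. Bezrukavnikov, \emph{Cohomology of tilting modules over quantum groups and $t$-structures on derived categories of coherent sheaves}, Invent. Math. 166 (2006).
\bibitem[BLPW]{BLPW} T. Braden, A. Licata, N. Proudfoot, B. Webster, \emph{Gale duality and Koszul duality}, Adv. Math. 225 (2010).
\bibitem[BK]{BK} J. Brundan, A. Kleshchev, \emph{Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras}, Invent. Math. 178 (2009).
\bibitem[CK]{CK} J. Chuang, R. Kessar, \emph{Symmetric groups, wreath products, Morita equivalences, and Brou\'e's abelian defect group conjecture}, Bull. London Math. Soc. 34 (2002).
\bibitem[CM]{CM} J. Chuang, H. Miyachi, \emph{Runner removal Morita equivalences}, Progr. Math. 284 (2010).
\bibitem[CMT]{CMT} J. Chuang, H. Miyachi, K. M. Tan, \emph{Parallelotope tilings and $q$-decomposition numbers}, arXiv:1607.02803.
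\bibitem[CR]{CR} J. Chuang, R. Rouquier, \emph{Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. 167 (2008).
\bibitem[CTa1]{CTa1} J. Chuang, K. M. Tan, \emph{Filtrations in Rouquier blocks of symmetric groups and Schur algebras}, Proc. London Math. Soc. 86 (2003).
\bibitem[CTa2]{CTa2} J. Chuang, K. M. Tan, \emph{Representations of wreath products of algebras}, Math. Proc. Cambridge Philos. Soc. 135 (2003).
\bibitem[CT]{CT} J. Chuang, W. Turner, \emph{Cubist algebras}, Adv. Math. 217 (2008).
\bibitem[EK]{EK} A. Evseev, A. Kleshchev, \emph{Blocks of symmetric groups, semicuspidal KLR algebras and zigzag Schur--Weyl duality}, Ann. of Math. 188 (2018).
\bibitem[GKV]{GKV} V. Ginzburg, M. Kapranov, E. Vasserot, \emph{Residue construction of Hecke algebras}, Adv. Math. 128 (1997).
\bibitem[KK]{KK} S.-J. Kang, M. Kashiwara, \emph{Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras}, Invent. Math. 190 (2012).
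\bibitem[Lo]{Lo} I. Losev, \emph{Highest weight $\mathfrak{sl}_2$-categorifications II: structure theory}, Trans. Amer. Math. Soc. 367 (2015).
\bibitem[Ma]{Ma} A. Mathas, \emph{Cyclotomic quiver Hecke algebras of type A}, arXiv:1310.2142.
\bibitem[MW]{MW} D. Munasinghe, B. Webster, \emph{Steadied Khovanov--Lauda--Rouquier algebras and local models for blocks}, arXiv:2503.02212.
\bibitem[RSVV]{RSVV} R. Rouquier, P. Shan, M. Varagnolo, E. Vasserot, \emph{Categorifications and cyclotomic rational double affine Hecke algebras}, Invent. Math. 204 (2016).
\bibitem[SVV]{SVV} P. Shan, M. Varagnolo, E. Vasserot, \emph{Koszul duality of affine Kac--Moody algebras and cyclotomic rational double affine Hecke algebras}, Adv. Math. 262 (2014).
\bibitem[W1]{W1} B. Webster, \emph{Knot invariants and higher representation theory I}, arXiv:1001.2020.
\bibitem[W2]{W2} B. Webster, \emph{Weighted Khovanov--Lauda--Rouquier algebras}, arXiv:1209.2463.
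\bibitem[W3]{W3} B. Webster, \emph{Rouquier's conjecture and diagrammatic algebra}, arXiv:1306.0074.
\bibitem[Wi]{Wi} G. Williamson, \emph{Schubert calculus and torsion explosion}, J. Amer. Math. Soc. 30 (2017).
\end{thebibliography}

\end{document}
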